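\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{algorithm}{Algorithm}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Data assimilation at infinite Reynolds number: global in time accuracy and the sharp H\"older threshold $1/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many observations are needed to reconstruct a three dimensional incompressible flow when the viscosity is arbitrarily small or zero. The flow is periodic and is stirred by white noise in its twelve lowest Fourier modes. We prove that the answer changes at the H\"older exponent $1/5$. Above it, the stirred modes and one more Fourier coefficient determine every weak solution of the Euler or Navier-Stokes equations. Finitely many noisy samples per unit time then recover the flow to any accuracy with high probability, uniformly in time and in the viscosity. It is enough that the structure functions be bounded with exponents $\zeta_2+\zeta_3>1$; Kolmogorov's theory predicts $5/3$. Below $1/5$, no finite number of modes suffices: we construct dissipative Euler solutions, with the same force, whose low modes are prescribed exactly for all time.
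\end{abstract}

\section{Introduction}

Data assimilation (DA) aims to recover the unobserved scales of a flow from the observed ones. Its mathematical basis is the theorem of Foias and Prodi \cite{FP} that finitely many modes determine the long time behavior of the 2D Navier-Stokes equations (NSE); see also \cite{JT}. Azouani, Olson, and Titi \cite{AOT} turned this property into a nudging algorithm. Larios, Rebholz, and Zerfas \cite{LRZ} proved that IMEX finite element versions of it are accurate globally in time, also in 3D, if the true solution is smooth and the observation spacing is small in terms of the viscosity $\nu$. Related results for finite elements, filters, and random forces are in \cite{GNT,SS,BFLZ}. For 3D weak solutions, \cite{BP} proves convergence under a condition on the data, and \cite{CDK,CP} construct time dependent determining wavenumbers and compare them with Kolmogorov's.

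In all of these works viscosity controls the unobserved scales, so the number of observations tends to infinity as $\nu\to0$. Simulations likewise find that synchronization of 3D turbulence needs data almost down to the dissipation scale \cite{YYK,ISKG}. Delay embedding can reduce the count to one nonlinear functional \cite{KKZ}, but it uses a finite dimensional attractor and is not uniform in $\nu$. This leaves a basic question open, the counterpart for DA of Lorenz's question on predictability \cite{Lo}: \emph{can a fixed set of large scale observations recover a turbulent flow, uniformly in the Reynolds number?} In the limit there is no viscous damping, the velocity is rough, and even the full initial state need not determine the solution \cite{LLZ}.

In this paper, we answer the question for the standard model of randomly stirred turbulence,
\begin{equation}\label{nse}
u_t+\dv(u\otimes u)-\nu\Delta u+\nabla p=f+\dot W,\qquad \dv u=0,\qquad 0\le\nu\le1,
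\end{equation}
on the three dimensional torus. Here $W$ is a Brownian motion in the twelve modes with $|k|=1$, and $f$ is Lipschitz in time. The answer is a dichotomy of Onsager type, in terms of the spatial H\"older exponent $\alpha$ of the velocity.
\begin{itemize}
\item If $\alpha>1/5$, thirteen Fourier coefficients, observed on any time interval, determine the flow on that interval. The reconstruction uses neither $\nu$ nor $f$, and its accuracy is uniform in $\nu\in[0,1]$ and in time (Theorems \ref{rigid} and \ref{global}). Intermittent flows are covered too, under the condition $\zeta_2+\zeta_3>1$.
\item If $\alpha<1/5$ and $\nu=0$, any finite set of modes can be prescribed, and so no such set determines the flow (Theorem \ref{flex}).
\end{itemize}
To our knowledge, these are the first results on determining modes for weak solutions of the Euler equations.

The exponent has a simple origin. The time derivative of a large scale coefficient contains the product of the stirred modes with neighboring coefficients. Over a time $\tau$ this product fluctuates by $\tau^{1/2}$, and correlating it with the stirred modes reveals the neighbors. It competes with the Reynolds stress of all the other scales, which fluctuates by at most $\tau^{2\alpha/(1-\alpha)}$. The signal dominates exactly when $\alpha>1/5$, and the procedure can then be repeated to reach every mode. When $\alpha<1/5$, the small scales can cancel the signal.

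Several ideas are borrowed. Separating terms by their roughness in time, and moving through Fourier space by the nonlinearity, come from work on hypoellipticity and control \cite{AS,MP,HM,KNS}. Our bound on the Reynolds stress adapts Isett's theorem on the time regularity of the energy \cite{Is2}, which rests on \cite{CET}; here the pressure does not drop out. The counterexample uses convex integration with transported Beltrami waves \cite{DS,Is1,BDIS}, a temporal corrector in the spirit of \cite{CL,GR}, and a vector potential identity as in \cite{BDSV}. Its new feature is that the low modes are held fixed exactly, although the force is rough. Without this constraint one can reach every $\alpha<1/3$ \cite{LLZ}.

The results concern what can be recovered in principle. We do not estimate the amplification of measurement noise, which we expect to be very large. Also, a bound on the structure functions that is uniform in $\nu$ is a hypothesis on the observed flow. We do not derive it from the equations.

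The paper proceeds as follows. Section 2 contains notation and three preliminary lemmas. Section 3 presents the reconstruction scheme and proves its accuracy. Section 4 proves that reconstruction fails below $1/5$, and section 5 lists open problems.

\section{Notation and Preliminaries}

Let $\Omega=(\R/2\pi\Z)^3$, with $L^2$ norm $\|\cdot\|$ and inner product $(\cdot,\cdot)$. Let $H$ be the space of real, mean zero, divergence free $L^2$ fields, and $H_N$ its subspace with frequencies $|k|\le N$. The orthogonal projections of $L^2$ onto them are $P$ and $P_N$. We set $Q=P-P_1$ and $\cT=\bigcup_NH_N$, and fix an orthonormal basis $e_1,\dots,e_{12}$ of $H_1$. We write $(\nabla\psi)_{ij}=\partial_j\psi_i$, $(\dv A)_i=\partial_jA_{ij}$, and $\Sigma_\psi=\frac12(\nabla\psi+\nabla\psi^T)$.

Let $J=[t_0,t_1]$, $W\in C(J;H_1)$, and $f\in W^{1,\infty}(J;H)$. A \emph{weak solution} of \eqref{nse} is a weakly continuous $u:J\to H$ such that, in the sense of distributions,
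\begin{equation}\label{weak}
\frac{d}{dt}(u-W,\psi)=(u\otimes u,\nabla\psi)+\nu(u,\Delta\psi)+(f,\psi)\qquad\forall\psi\in\cT .
\end{equation}
No energy inequality or adaptedness is required. We measure $u$ by its energy, dissipation, and structure functions:
\[
\cN_J(u):=\sup_J\|u\|^2+\nu\int_J\|\nabla u\|^2dt+\sum_{p=2,3}\ \sup_{h\ne0}|h|^{-\zeta_p}\int_J\|u(\cdot+h)-u\|_{L^p}^p\,dt .
\]
The second term is omitted if $\nu=0$. We take $0<\zeta_2\le2$ and $0\le\zeta_3<1$. The restriction $\zeta_3<1$ costs nothing, since a larger $\zeta_3$ can be lowered while keeping $\zeta_2+\zeta_3>1$. A bound in $C^\alpha(\Omega)$ corresponds to $\zeta_p=p\alpha$.

Fix a smooth radial function $0\le\vartheta\le1$ that equals $1$ on $|\xi|\le1$ and $0$ on $|\xi|\ge2$. Let $g_\Lambda$ denote $g$ filtered by the multiplier $\vartheta(k/\Lambda)$. Set $\Delta_0g=g_1$, $\Delta_pg=g_{2^p}-g_{2^{p-1}}$, and
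\[
\|g\|_{\cB}:=\sum_{p\ge0}2^{p/3}\|\Delta_pg\|_{L^3}.
\]
This is the norm of $B^{1/3}_{3,1}$, on which $P$ and multiplication by a smooth function are bounded.

Suppose $\cN_J(u)\le K$ and put $\alpha=\zeta_3/3$. Writing filters as averages of increments, as in \cite{CET}, gives $\|u\|_{L^3(J\times\Omega)}\le C$, $\|\Delta_pu\|_{L^3(J\times\Omega)}\le C2^{-p\alpha}$, and for $\Lambda\ge1$,
\begin{equation}\label{cet}
\begin{aligned}
\|u-P_\Lambda u\|_{L^2(J\times\Omega)}^2&\le C\Lambda^{-\zeta_2}, &\quad
\|(u\otimes u)_\Lambda-u_\Lambda\otimes u_\Lambda\|_{L^{3/2}(J\times\Omega)}&\le C\Lambda^{-2\alpha},\\
\|\nabla u_\Lambda\|_{L^3(J\times\Omega)}&\le C\Lambda^{1-\alpha}, &
\|u_\Lambda\|_{L^3(J;\cB)}&\le C\Lambda^{1/3-\alpha}.
\end{aligned}
\end{equation}

The following bound on the nonlinear term is used on both sides of the threshold.

\begin{lemma}\label{tri}
For $\psi\in\cT$ there is a constant $C_\psi$ such that, for all $U\in\cT$ and $Z\in H_1$,
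\[
\big|\big(U\otimes U,\nabla P[\Sigma_\psi(U-Z)]\big)\big|\le C_\psi\big(\|U\|_\cB+\|Z\|\big)^3 .
\]
\end{lemma}
\begin{proof}
Let $\Sigma=\Sigma_\psi$ and $\tilde U=U-Z$. Up to a constant vector, $P(\Sigma\tilde U)=\Sigma\tilde U-G$, where $G$ is a gradient and $\|G\|_\cB\le C\|\tilde U\|_\cB$. After integrating by parts there are two terms. The first is
\[
(U\cdot\nabla U,\Sigma\tilde U)=(U\cdot\nabla Z,\Sigma\tilde U)-\tfrac12\big((U\cdot\nabla\Sigma)\tilde U,\tilde U\big),
\]
which H\"older's inequality controls. The second is $(U\cdot\nabla U,G)$. If $A,B$ are divergence free and $G'$ is a gradient, then $\nabla G'$ is symmetric, and so
\[
(A\cdot\nabla B,G')=-(A\cdot\nabla G',B)=(B\cdot\nabla A,G').
\]
Thus in $(\Delta_pU\cdot\nabla\Delta_qU,\Delta_nG)$ the derivative can be placed on the factor of lowest frequency. By Bernstein's inequality, this term is at most
\[
C2^{(p+q+n)/3}\|\Delta_pU\|_{L^3}\|\Delta_qU\|_{L^3}\|\Delta_nG\|_{L^3}.
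\]
Summing over $p,q,n$ finishes the proof.
\end{proof}

\subsection{Forcing preliminaries}

Fix $\sigma_1,\dots,\sigma_{12}>0$, and write $d_\tau a(t)=a(t+\tau)-a(t)$. A path $Z=\sum z_je_j$ on $J$ is \emph{Brownian-like} if it is $\theta$-H\"older for every $\theta<1/2$ and, as $\tau=2^{-n}\to0$,
\begin{equation}\label{qv}
\sup_{t_0\le t\le t_1-\tau}\Big|\int_{t_0}^t\big(\tau^{-1}d_\tau z_i\,d_\tau z_j-\sigma_j^2\delta_{ij}\big)\,ds\Big|\to0\qquad\text{for all } i,j .
\end{equation}

\begin{lemma}\label{brown}
Let $W=\sum\sigma_j\beta_je_j$, with independent standard Brownian motions $\beta_j$. Then $W$ is almost surely Brownian-like on every compact interval. If $W$ is Brownian-like, so is $P_1u$ for every weak solution $u$.
\end{lemma}
\begin{proof}
H\"older continuity is classical. For a standard Brownian motion $\beta$, the variable $\tau^{-1}\int_{t_0}^t(d_\tau\beta)^2ds$ has mean $t-t_0$. Its variance is $O(\tau)$, because values of $d_\tau\beta$ at distance more than $\tau$ are independent. By the Borel-Cantelli lemma it converges almost surely along $\tau=2^{-n}$ for all rational $t$. Monotonicity in $t$ makes the convergence uniform, and polarization gives \eqref{qv}. Finally, $P_1u-W$ is Lipschitz by \eqref{weak}, and a Lipschitz perturbation changes the integrand in \eqref{qv} by $O(\tau^\theta)$.
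\end{proof}

\subsection{Additional preliminaries}

For $e\in H_1$ and $\psi\in Q\cT$, define $L_e\psi:=2Q(\Sigma_\psi e)$, and put $L_j=L_{e_j}$. Then
\begin{equation}\label{Lj}
(e\otimes w+w\otimes e,\nabla\psi)=(w,L_e\psi)\qquad\forall w\in QH .
\end{equation}

\begin{lemma}\label{irred}
If a nonzero subspace $\cS\subset Q\cT$ is invariant under $L_1,\dots,L_{12}$, then $\cS=Q\cT$.
\end{lemma}
\begin{proof}
We replace $\cS$ by its complex span. It is invariant under $L_e$ for $e=a\ee^{ij\cdot x}$, where $j\in\Z^3$, $|j|=1$, and $a\perp j$. Let $F_k=\{b\in\mathbb C^3:b\cdot k=0\}$ and $l=k+j$. Then $L_e(b\ee^{ik\cdot x})=i(T_ab)\ee^{il\cdot x}$, where $T_ab$ is the projection onto $F_l$ of $(a\cdot k)b+(a\cdot b)k$ if $|l|>1$, and is zero otherwise. If $k$ is parallel to $j$, then $T_a=0$.

Call the step from $k$ to $l$ \emph{admissible} if $|k|,|l|>1$ and $k$ is not parallel to $j$. For such a step, let $n$ be a unit normal to the plane of $j$ and $k$, let $x^\perp=n\times x$, and let $c=j^\perp\cdot k\neq0$. Using $k\cdot l^\perp=c$ and $k\cdot l+j\cdot k=|l|^2-1$, we find
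\begin{equation}\label{T}
T_nn=\frac{c}{|l|^2}\,l^\perp,\qquad T_nk^\perp=0,\qquad T_{j^\perp}n=cn,\qquad T_{j^\perp}k^\perp=c\Big(1-\frac1{|l|^2}\Big)l^\perp .
\end{equation}
In particular $T_{j^\perp}:F_k\to F_l$ is a bijection. Any two lattice points with $|k|>1$ are joined by admissible steps. Indeed, we may step off the coordinate axes, move outward to a corner of a large cube $[-M,M]^3$, and pass between corners along its edges.

Take a nonzero element of $\cS$ with the fewest frequencies, and suppose that it has two, $k\ne k'$. Choose $j$ not parallel to $k'-k$, and a large integer $M$. Apply the bijections along an admissible path from $k'$ to $k'-k+Mj$, and then take one more step in the direction $j$. The component that started at $k'$ survives. The one that started at $k$ is at $Mj$ before the last step, and is annihilated. This contradicts minimality. Hence $\cS$ contains some $b\ee^{ik\cdot x}\neq0$.

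The vectors $j\times k$ span $F_k$, so we can choose $j$ with $b\cdot(j\times k)\ne0$ and $j\cdot k\ge0$. This step is admissible, and $T_nb$, $T_{j^\perp}b$ span $F_l$ by \eqref{T}. Thus $\cS\supset F_l\ee^{il\cdot x}$, and the bijections carry this inclusion to every other frequency.
\end{proof}

\section{A reconstruction scheme and its analysis}

Fix any nonzero $\varphi\in Q\cT$, for example $\varphi=(0,0,\cos(x_1+x_2))^T$. The \emph{thirteen signals} are
\[
(u(t),e_1),\ \dots,\ (u(t),e_{12}),\ (u(t),\varphi).
\]
The first twelve are used to choose gains, which are then applied to samples of the last.

\begin{algorithm}\label{alg}
Given $J=[t_0,t_1]$, the observed path $Z=P_1u$ on $J$, and a target resolution $N$, choose $M$ and $g_0,\dots,g_M\in H_N$ as in Theorem \ref{rigid}. Take measurements $y_i$ of $(u(s_i),\varphi)$ at the times $s_i=t_0+i(t_1-t_0)/M$, and set
\[
v:=g_0+\sum_{i=1}^My_i\,g_i .
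\]
\end{algorithm}

We first show that the Reynolds stress of the unforced modes is more regular in time than Brownian motion.

\begin{lemma}\label{stress}
Let $u$ be a weak solution with $\cN_J(u)\le K$ and $\|f\|_{W^{1,\infty}(J;H)}\le K$. For $\psi\in\cT$, let $a=(Qu\otimes Qu,\nabla\psi)$. Then
\[
\int_{t_0}^{t_1-\tau}|d_\tau a|\,dt\le C\tau^\gamma,\qquad \gamma:=\frac{\zeta_2}{1+\zeta_2-\zeta_3},
\]
where $C$ depends only on $K,J,\psi,\zeta_2,\zeta_3$. We have $\gamma>1/2$ if and only if $\zeta_2+\zeta_3>1$.
\end{lemma}
\begin{proof}
Take $\Lambda\ge2$ with $\psi\in H_{\Lambda/2}$. Put $\Sigma=\Sigma_\psi$, $Z=P_1u$, $U=u_\Lambda$, $\tilde U=QU=U-Z$, and $a^\Lambda=(\Sigma\tilde U,\tilde U)$. The field $\Sigma(Qu-\tilde U)$ has only frequencies above $\Lambda/2$, so
\[
|a-a^\Lambda|=|(\Sigma(Qu-\tilde U),Qu+\tilde U)|\le C\|u-P_{\Lambda/2}u\|^2 .
\]
By \eqref{cet}, $\|a-a^\Lambda\|_{L^1(J)}\le C\Lambda^{-\zeta_2}$. Since $QW=0$, equation \eqref{weak} gives
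\[
\frac12\frac{d}{dt}a^\Lambda=\big((u\otimes u)_\Lambda,\nabla Q(\Sigma\tilde U)\big)-\nu\big(\nabla\tilde U,\nabla(\Sigma\tilde U)\big)+(Qf_\Lambda,\Sigma\tilde U).
\]
The last two terms are at most $C\nu\|\nabla u\|^2+C$, and so are bounded in $L^1(J)$. Replacing $Q$ by $P$ in the first term changes it by a bounded amount. By \eqref{cet} and the boundedness of $P$ on $L^3$, replacing $(u\otimes u)_\Lambda$ by $U\otimes U$ then changes it by at most $C\Lambda^{1-\zeta_3}$ in $L^1(J)$. What remains has the same bound, by Lemma \ref{tri} and \eqref{cet}. Therefore
\[
\int_{t_0}^{t_1-\tau}|d_\tau a|\,dt\le C\big(\Lambda^{-\zeta_2}+\tau\Lambda^{1-\zeta_3}\big).
\]
For small $\tau$ take $\Lambda=\tau^{-1/(1+\zeta_2-\zeta_3)}$. For the other $\tau$, use that $a$ is bounded.
\end{proof}

We can now prove that the scheme is accurate, uniformly in the viscosity.

\begin{theorem}\label{rigid}
Assume $\zeta_2+\zeta_3>1$. Let $Z$ be Brownian-like on $J$, and let $K,\varepsilon>0$ and $N\ge1$. There are $M$ and $g_0,\dots,g_M\in H_N$ with the following property. For every $\nu\in[0,1]$, every $f$ with $\|f\|_{W^{1,\infty}(J;H)}\le K$, and every weak solution with $P_1u=Z$ and $\cN_J(u)\le K$, Algorithm \ref{alg} satisfies
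\[
\|P_Nu(t_1)-v\|\le\varepsilon+\sum_{i=1}^M\|g_i\|\,\big|y_i-(u(s_i),\varphi)\big| .
\]
Consequently, two weak solutions with Brownian-like forcing paths and finite $\cN_J$ coincide on $J$ if their thirteen signals coincide on $J$. Their viscosities and forces need not be assumed equal.
\end{theorem}

\begin{remark}
For $\nu=0$ the theorem covers all weak solutions in $L^\infty(J;C^\alpha)$ with $\alpha>1/5$. When $\alpha<1/3$, infinitely many of these start from each smooth initial datum \cite{LLZ}. The thirteen signals tell them all apart.
\end{remark}

\begin{remark}
For a fixed $\nu>0$, every weak solution in $L^2(J;H^1)$ has finite $\cN_J$ with $(\zeta_2,\zeta_3)=(2,0)$. A hypothesis beyond finite energy and dissipation is thus needed only to keep $K$ fixed as $\nu\to0$. Kolmogorov's values $(2/3,1)$ meet it with a wide margin.
\end{remark}

\begin{proof}
Throughout this proof, ``uniformly'' refers to all $\nu,f,u$ as in the statement. For $\psi\in Q\cT$ let $y_\psi=(u,\psi)$. By \eqref{weak}, $y_\psi$ and $y_\psi'$ are uniformly bounded. Inserting $u=Z+Qu$ and using \eqref{Lj}, we obtain
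\begin{equation}\label{split}
y_\psi'=a_\psi+c_\psi+\sum_{i=1}^{12}z_i\,y_{L_i\psi},
\end{equation}
where $a_\psi=(Qu\otimes Qu,\nabla\psi)+\nu y_{\Delta\psi}+(f,\psi)$ and $c_\psi=(Z\otimes Z,\nabla\psi)$. The function $c_\psi$ is known. By Lemma \ref{stress}, $\|d_\tau a_\psi\|_{L^1}\le C\tau^\gamma$ uniformly, with $1/2<\gamma<1$.

Let $\cS$ be the set of $\psi\in Q\cT$ with the following property: for all $\chi\in C_c^\infty(t_0,t_1)$ and $\varepsilon'>0$ there are $\kappa\in C_c^\infty(t_0,t_1)$ and $\kappa_0\in\R$ such that, uniformly,
\[
\Big|\int\chi\,y_\psi\,dt-\kappa_0-\int\kappa\,y_\varphi\,dt\Big|\le\varepsilon' .
\]
This is a subspace that contains $\varphi$. We claim that it is invariant under each $L_j$.

Let $\psi\in\cS$ and $\chi\in C_c^\infty(t_0,t_1)$, and fix $\theta\in(1-\gamma,1/2)$. For small $\tau=2^{-n}$ set $\rho=\sigma_j^{-2}\tau^{-1}\chi\,d_\tau z_j$, so that $|\rho|\le C\tau^{\theta-1}$. Apply $d_\tau$ to \eqref{split} and integrate against $\rho$:
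\begin{equation}\label{demod}
\int\rho\,d_\tau y_\psi'-\int\rho\,d_\tau c_\psi
=\int\rho\,d_\tau a_\psi+\sum_i\int\rho\,z_i(\cdot+\tau)\,d_\tau y_{L_i\psi}+\sum_i\int\rho\,(d_\tau z_i)\,y_{L_i\psi}.
\end{equation}
The first two terms on the right are uniformly $O(\tau^{\theta+\gamma-1})$ and $O(\tau^\theta)$. The functions $\chi y_{L_i\psi}$ are uniformly Lipschitz. Hence an integration by parts and \eqref{qv} show that the last sum tends uniformly to $\int\chi\,y_{L_j\psi}$. Fix $\tau$ so that the right side is within $\varepsilon'/3$ of this limit.

On the left, the second term is a known constant, and the first equals $\int(\rho(t-\tau)-\rho(t))y_\psi'(t)\,dt$. Approximating the continuous function $\rho(\cdot-\tau)-\rho$ by some $\tilde\chi\in C_c^\infty(t_0,t_1)$, we see that this term is uniformly within $\varepsilon'/3$ of $-\int\tilde\chi'y_\psi$. We now use $\psi\in\cS$, with test function $-\tilde\chi'$ and tolerance $\varepsilon'/3$. This proves that $L_j\psi\in\cS$.

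By Lemma \ref{irred}, $\cS=Q\cT$. Let $\psi$ run through an orthonormal basis of $QH_N$. If $\chi\ge0$ has integral one and is supported close to $t_1$, then $\int\chi y_\psi$ is uniformly close to $y_\psi(t_1)$. Each $\int\kappa y_\varphi$ is uniformly close to its Riemann sum at the points $s_i$ when $M$ is large. Combining these approximations, and including $Z(t_1)$ in $g_0$, gives the estimate.

For the last statement, apply the estimate on $[t_0,t]$ with exact data and arbitrary $N$ and $\varepsilon$. The two solutions then agree for $t>t_0$, and at $t_0$ by weak continuity.
\end{proof}

We turn to global in time accuracy. Now all thirteen signals are sampled with noise, and the model may be inexact. We say that $u$ has \emph{model error at most $\delta$} if \eqref{weak} holds with an extra term $(E,\nabla\psi)$, where $\|E\|_{L^\infty}\le\delta$.

\begin{theorem}\label{global}
Assume $\zeta_2+\zeta_3>1$, let $W$ be the Brownian motion of Lemma \ref{brown}, and let $K,\varepsilon>0$. There are $M$, $\delta>0$, and a Borel map $\mathcal V:\R^{13M}\to L^2(0,1;H)$ such that, for each $t\ge0$, the following holds with probability at least $1-\varepsilon$. Let $J=[t,t+1]$, $\nu\in[0,1]$, and $\|f\|_{W^{1,\infty}(J;H)}\le K$. Let $u$ have model error at most $\delta$ and $\cN_J(u)\le K$. If $y$ lists the thirteen signals at the times $t+i/M$, $1\le i\le M$, with errors at most $\delta$, then
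\[
\|u(t+\cdot)-\mathcal V(y)\|_{L^2(0,1;H)}\le\varepsilon .
\]
\end{theorem}

\begin{remark}
The sampling rate, the noise tolerance, and the estimator depend on neither $t$ nor $\nu$. By Markov's inequality, a bound on the expectation of $\cN_J(u)$ can replace the pathwise bound.
\end{remark}

\begin{proof}
By Lemma \ref{brown} and inner regularity, there is a compact set $\mathcal W\subset C([0,1];H_1)$ of Brownian-like paths that contains $W(t+\cdot)-W(t)$ with probability at least $1-\varepsilon$. It does not depend on $t$. Let $\mathcal A_\delta$ be the set of all $u$ as in the statement, on $[0,1]$, with forcing path in $\mathcal W$.

Consider $u_n\in\mathcal A_{1/n}$. Each Fourier coefficient is bounded and equicontinuous, and the tails are uniformly small by \eqref{cet}. So a subsequence converges in $L^2(0,1;H)$, with uniform convergence of each coefficient. We may assume that the viscosities and forcing paths converge, and that the forces $f_n$ converge weakly. We can then pass to the limit in \eqref{weak}, and $\cN_{[0,1]}$ is lower semicontinuous. Thus the limit lies in $\mathcal A_0$.

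We claim that for some $M$, with $\delta=1/M$, any two elements of $\mathcal A_\delta$ whose samples differ by at most $3\delta$ are within $\varepsilon$ of each other. Otherwise, letting $M\to\infty$ produces two distinct elements of $\mathcal A_0$ with the same thirteen signals. This contradicts Theorem \ref{rigid}.

Choose a sequence in $\mathcal A_\delta$ whose sample vectors are dense among those of $\mathcal A_\delta$. Let $\mathcal V(y)$ be its first member whose samples are within $2\delta$ of $y$, and zero if there is none. In the situation of the theorem, with $W(t+\cdot)-W(t)\in\mathcal W$, such a member exists, and the claim gives the bound.
\end{proof}

\section{Failure of reconstruction below the exponent $1/5$}

We now show that the threshold in section 3 cannot be lowered. We work on the whole time axis; a Brownian path on a compact interval can be extended by constants. The space $C_b^m$ consists of functions with bounded continuous derivatives up to order $m$.

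\begin{theorem}\label{flex}
Let $W:\R\to H_1$ be bounded and uniformly $\theta$-H\"older for every $\theta<1/2$. Let $0<\alpha_0<1/5$, $N\ge1$, $V\in C_b^2(\R;H_N)$, and $\cE\in C^1_b(\R)$. For every sufficiently large constant $c$, equation \eqref{nse} with $\nu=0$ and $f=0$ has a weak solution $u\in C_b(\R;C^{\alpha_0}(\Omega))$ such that
\[
P_Nu(t)=W(t)+V(t),\qquad\|u(t)-W(t)\|^2=c+\cE(t)\qquad\forall t\in\R .
\]
\end{theorem}

\begin{remark}\label{pair}
Suppose that all modes $|k|\le N_0$ are observed, where $N_0\ge1$. Take any $\psi\in\cT$ orthogonal to $H_{N_0}$, and apply the theorem with $V=0$ and with $V=\psi$, for large $N$ and the same $c$. The two solutions have the same force, observations, and kinetic energy. They stay at distance at least $\|\psi\|$ for all time. Since $\zeta_2+\zeta_3=5\alpha_0$ here, the constant $1$ in Theorems \ref{rigid} and \ref{global} is optimal, however many modes are observed.
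\end{remark}

\begin{remark}
Smooth Euler solutions satisfy $\frac{d}{dt}\|u-W\|^2=-2(u\otimes u,\nabla W)$. For constant $V$ the right side vanishes, by \eqref{weak}. So the solutions in Remark \ref{pair} strictly dissipate energy if $\cE'<0$. The obstruction also affects small positive viscosity. The iterates $v_q$ below are smooth in space, have the prescribed low modes, and solve the NSE with $\nu=\lambda_q^{-2}$, bounded $\cN_J$, and model error tending to zero.
\end{remark}

\begin{proof}
The proof is an iteration. In each step, a temporal corrector averages the current stress along trajectories, and fast waves cancel the average. The corrector may not change the low modes, so the waves must also cancel the low frequency part of the stress at each instant.

\medskip\noindent\textit{Step 1: the induction.}
Let $\|\cdot\|_\infty$ be the supremum norm on $\R\times\Omega$. For $F\in H$, the matrix $\cR F:=2\Sigma_{\Delta^{-1}F}$ is symmetric and trace free, and $\dv\cR F=F$. Set $\|F\|_*:=\sup_p2^{-p}\|\Delta_pPF\|_\infty$. Bernstein's inequality gives
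\begin{equation}\label{star}
\|F\|_*\le C\|F\|_\infty,\qquad\|\dv E\|_*\le C\|E\|_\infty,\qquad\|\cR F\|_\infty\le C\log\Lambda\,\|F\|_*,
\end{equation}
the last for $F$ with values in $H_\Lambda$, $\Lambda\ge2$.

Fix $\alpha\in(\alpha_0,1/5)$. Because $\alpha<1/5$, we can choose $b>1$, $\theta<1/2$, and $\eta>0$ with
\begin{equation}\label{par}
3\eta\le(b-1)\big(1-\alpha(4b+1)\big),\qquad 2\alpha b^2+\eta\le\theta(1-\alpha).
\end{equation}
Let $\lambda_q=\lambda_0^{b^q}$ and $\delta_q=\delta_1(\lambda_1/\lambda_q)^{2\alpha}$. Given $v_q$, define
\[
\cF(v_q):=\partial_t(v_q-W)+P\dv(v_q\otimes v_q),\qquad R_q:=-\cR\cF(v_q),\qquad G_q:=\frac{c+\cE-\|v_q-W\|^2}{3|\Omega|}.
\]
We construct $v_q\in C(\R;H_{\lambda_q})$, with $v_q-W$ of class $C^1$ in time and $P_Nv_q=W+V$, such that
\begin{equation}\label{ind}
\|R_q\|_\infty\le\delta_{q+1},\qquad|G_q-3C_0\delta_{q+1}|\le C_0\delta_{q+1},\qquad\|v_q-v_{q-1}\|_\infty\le C_1\delta_q^{1/2}.
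\end{equation}
The last condition is required for $q\ge1$. The constants $C_0,C_1$ are fixed below and depend only on $N$. By Bernstein's inequality, such a sequence converges in $C_b(\R;C^{\alpha_0})$, and its limit has all the stated properties.

Start with $v_0=W+V$ and $\delta_1=c/(9|\Omega|C_0)$. For large $c$ we have $\delta_1\ge1$, and \eqref{ind} holds for $q=0$. The number $\lambda_0\ge N$ is chosen last, and large. Constants implied by $\lesssim$ are independent of $q$ and $\lambda_0$.

Suppose $v_0,\dots,v_q$ are given. Write $v=v_q$, $\tilde v=v-W$, $R=R_q$, $\lambda=\lambda_q$, $\lambda_+=\lambda_{q+1}$, $\delta=\delta_{q+1}$, and $\delta_+=\delta_{q+2}$. Put
\[
s=\lambda^{-\eta},\quad r=\frac{\delta_+}{\delta},\quad\omega=\delta_q^{1/2}\lambda,\quad\tau=\frac{sr}{\omega},\quad\ell=sr\tau,\quad\kappa=\lceil s\lambda_+\rceil .
\]
Then $\delta_qr\le\delta$, $\omega\ge\lambda^{1-\alpha}$, $\delta_+\ge\lambda^{-2\alpha b^2}$, and
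\[
\frac{\delta^{3/2}\delta_q^{1/2}\lambda}{\delta_+^2\lambda_+}=\lambda^{(b-1)(\alpha(4b+1)-1)}\le s^3 .
\]
Together with \eqref{par}, these relations give
\begin{equation}\label{num}
\frac{\delta^{1/2}}{\tau\kappa}\le s\delta_+,\qquad\frac\lambda\kappa\le sr,\qquad1\le\delta_q\omega\le\frac\delta\tau,\qquad\max\{\ell^\theta,\lambda^{-1}\}\le s\delta_+ .
\end{equation}
Write $h=O_\lambda(K)$ if $\|\nabla^mh\|_\infty\lesssim K\lambda^m$ for each $m\ge0$, with constants that may depend on $m$. Only finitely many $m$ will be used. Summing \eqref{ind} over the previous steps and using Bernstein's inequality, we get
\begin{equation}\label{vb}
v=O_\lambda(1),\qquad\nabla v=O_\lambda(\omega),\qquad\sup_t\|v\|_\cB^3\lesssim\delta_q\omega,\qquad R=O_\lambda(\delta).
\end{equation}

We will also use a nonstationary phase bound. Suppose $A=O_\lambda(K)$, $\nabla\xi=O_\lambda(1)$, $|\nabla\xi|\ge1/2$, and $A$ and $\ee^{i\kappa\xi}$ are periodic. Then for every $m$,
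\begin{equation}\label{osc}
\|A\ee^{i\kappa\xi}\|_*\lesssim\frac K\kappa,\qquad\Big|\int_\Omega A\ee^{i\kappa\xi}dx\Big|\lesssim K\kappa^{-m}.
\end{equation}
To see this, write
\[
A\ee^{i\kappa\xi}=\dv\Big(\frac{A\otimes\nabla\xi}{i\kappa|\nabla\xi|^2}\,\ee^{i\kappa\xi}\Big)+A_1\ee^{i\kappa\xi},\qquad A_1=O_\lambda(K\lambda/\kappa),
\]
and iterate, noting that $\lambda/\kappa\le s\le\kappa^{-\eta/b}$.

\medskip\noindent\textit{Step 2: the temporal corrector.}
Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\chi^2(t-n)=1$, and let $\chi_n(t)=\chi(t/\tau-n)$. Then $\int\chi_n^2=\tau$. Let $D_t=\partial_t+v\cdot\nabla$. Let $X_n(t,\cdot)$ be the flow of $v$ with $X_n(n\tau,x)=x$, and let $\Phi_n(t,\cdot)$ be its inverse, so that $D_t\Phi_n=0$. Objects with index $n$ are considered only for $|t-n\tau|\le\tau$. Since $\tau\omega=sr$ is small, Gr\"onwall's inequality and \eqref{vb} give
\begin{equation}\label{flow}
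\nabla X_n-I=O_\lambda(sr),\qquad\nabla\Phi_n-I=O_\lambda(sr).
\end{equation}
Define the average of $R$ along trajectories by
\[
R^n(t,x)=\frac1\tau\int\chi_n^2(t')\,R\big(t',X_n(t',\Phi_n(t,x))\big)\,dt',\qquad\bar R=\sum_n\chi_n^2R^n .
\]
Then $R^n$ is symmetric and trace free, $|R^n|\le\delta$, $R^n=O_\lambda(\delta)$, and $D_tR^n=0$. Let $S_n$ solve $D_tS_n=\chi_n^2(R-R^n)$ with $S_n=0$ at $t=(n-1)\tau$. The source has integral zero along each trajectory, so $S_n$ vanishes near both ends of its time interval. Hence $S=\sum S_n$ satisfies
\[
D_tS=R-\bar R,\qquad S=O_\lambda(\tau\delta).
\]

Set $Y=P\dv S$ and $w_1=Y-P_NY$. We can write $Y=\dv S+\nabla\pi$ and $Y_l=\partial_j\Psi_{lj}$, where
\[
\pi=-\Delta^{-1}\dv\dv S,\qquad\Psi_{lj}=\Delta^{-1}(\partial_jY_l-\partial_lY_j).
\]
Both are multipliers of order zero applied to $S$. Summing dyadic blocks gives $\|\pi\|_\infty+\|\Psi\|_\infty\lesssim\tau\delta\log\lambda$, and likewise
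\begin{equation}\label{w1}
\|w_1\|_\infty\lesssim\tau\delta\lambda\log\lambda\le sr\delta^{1/2}\log\lambda .
\end{equation}
Since $\dv v=0$ and $\Psi$ is antisymmetric,
\[
v\cdot\nabla Y+Y\cdot\nabla v=\dv(v\cdot\nabla S+E)+\nabla(v\cdot\nabla\pi),\qquad E_{ij}=\Psi_{lj}\partial_lv_i-S_{il}\partial_lv_j-\pi\,\partial_iv_j .
\]
Here $\|E\|_\infty\lesssim\omega\tau\delta\log\lambda=s\delta_+\log\lambda$. Integration by parts bounds $P_NY$ and $P_N\dv(v\cdot\nabla S)$ by $C\tau\delta\le Cs\delta_+$. As $\partial_tw_1=(P-P_N)\dv(R-\bar R-v\cdot\nabla S)$, we conclude that
\begin{equation}\label{e1}
\big\|\partial_tw_1+\dv(v\otimes w_1+w_1\otimes v)-(P-P_N)\dv(R-\bar R)\big\|_*\lesssim s\delta_+\log\lambda .
\end{equation}

\medskip\noindent\textit{Step 3: the low frequency stress.}
Let $\varrho=\cR P_N\dv R$ and $\bar\varrho=\cR P_N\dv\bar R$. They take values in a fixed finite dimensional space, and are bounded by $C(N)\delta$. From $\partial_t\bar R=\sum(\chi_n^2)'R^n-v\cdot\nabla\bar R$ and integration by parts, we get $\|\partial_t\bar\varrho\|_\infty\lesssim\delta/\tau$.

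The induction carries no information on time derivatives of $R$. For $\varrho$ we recover it from the constraint $P_N\tilde v=V$. For $\psi$ in a basis of $H_N$, the equation $\partial_t\tilde v+P\dv(v\otimes v+R)=0$ gives
\[
(R,\nabla\psi)=(V',\psi)-(W\otimes\tilde v+\tilde v\otimes W+W\otimes W,\nabla\psi)-(\Sigma_\psi\tilde v,\tilde v).
\]
The same equation shows that $P_{N+1}\tilde v$ is uniformly Lipschitz. So the first two terms on the right are uniformly $\theta$-H\"older. For the last, Lemma \ref{tri}, \eqref{vb}, and \eqref{num} yield
\[
\Big|\frac d{dt}(\Sigma_\psi\tilde v,\tilde v)\Big|=2\big|\big(v\otimes v+R,\nabla P(\Sigma_\psi\tilde v)\big)\big|\lesssim\delta_q\omega+\delta\omega\lesssim\frac\delta\tau .
\]
Thus over a time $\ell$, the function $\varrho$ changes by at most $C(\ell\delta/\tau+\ell^\theta)\lesssim s\delta_+$. This is the only place where the H\"older exponent of $W$ enters. Let $\varrho^\ell$ be a mollification of $\varrho$ in time at scale $\ell$, and put $\Gamma=\varrho^\ell-\bar\varrho$. Then $\Gamma$ is symmetric and trace free. Since $s\delta_+/\ell=\delta/\tau$,
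\begin{equation}\label{e2}
\|\Gamma\|_\infty\le2C(N)\delta,\qquad D_t\Gamma=O_\lambda(\delta/\tau),\qquad\|P_N\dv(R-\bar R)-\dv\Gamma\|_*\lesssim s\delta_+ .
\end{equation}

\medskip\noindent\textit{Step 4: the waves.}
Let $\mathcal K_0$ and $\mathcal K_1$ consist of the cyclic permutations of $(\pm1,\pm2,0)$ and of $(\pm2,\pm1,0)$, respectively. These sets are disjoint. For $k$ in either of them, choose a unit vector $B_k\in\mathbb C^3$ with $ik\times B_k=|k|B_k$ and $B_{-k}=\overline{B_k}$. Then
\[
B_k\otimes B_{-k}+B_{-k}\otimes B_k=I-\tfrac15\,k\otimes k .
\]
For each set, these six matrices form a basis of the symmetric matrices, and their sum is $4I$. Hence there are $\varepsilon_0>0$ and smooth positive functions $\gamma_k=\gamma_{-k}$ such that
\begin{equation}\label{geo}
I+A=\sum_{k\in\mathcal K_i}\gamma_k(A)^2B_k\otimes B_{-k}\qquad\text{for symmetric $A$ with }|A|\le\varepsilon_0,\quad i=0,1 .
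\end{equation}
Also, expanding the identity $B_l\times(k\times B_k)+B_k\times(l\times B_l)=0$ shows that
\begin{equation}\label{bel}
M_{kl}(k+l)=0,\qquad M_{kl}:=B_k\otimes B_l+B_l\otimes B_k-(B_k\cdot B_l)I .
\end{equation}

Fix $C_0=(1+2C(N))/\varepsilon_0$ and let $\rho(t)=G_q(t)-3C_0\delta_+$. Then $C_0\delta\le\rho\le4C_0\delta$. From
\[
\frac12\frac d{dt}\|\tilde v\|^2=(R,\nabla\tilde v)-(v\otimes v,\nabla W)
\]
we get $|\rho'|\lesssim1+\delta\omega\lesssim\delta/\tau$. For $n\in\Z$ and $k\in\mathcal K_{n\bmod2}$, define
\[
a_{n,k}=\chi_n\,\rho^{1/2}\,\gamma_k\Big(\frac{R^n+\Gamma}\rho\Big),\qquad\xi_{n,k}=k\cdot\Phi_n,
\]
\[
w_0=\sum_{n,k}a_{n,k}B_k\ee^{i\kappa\xi_{n,k}},\qquad w_2=\frac{\curl w_0}{\sqrt5\,\kappa}=\sum_{n,k}A_{n,k}\ee^{i\kappa\xi_{n,k}},
\]
where $A_{n,k}=5^{-1/2}(\kappa^{-1}\nabla a_{n,k}+ia_{n,k}\nabla\xi_{n,k})\times B_k$. These fields are real and periodic, and $w_2$ takes values in $H$. At most $24$ terms are nonzero at any time. So we can fix $C_1$, depending only on $N$, with $\|w_0\|_\infty\le\frac12C_1\delta^{1/2}$.

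By \eqref{e2} and $D_tR^n=0$, we have $a_{n,k}=O_\lambda(\delta^{1/2})$ and $D_ta_{n,k}=O_\lambda(\delta^{1/2}/\tau)$. Using \eqref{num}, \eqref{flow}, and $D_t\nabla=\nabla D_t-(\nabla v)^T\nabla$, we find
\begin{equation}\label{amp}
A_{n,k}-a_{n,k}B_k=O_\lambda(sr\delta^{1/2}),\qquad D_tA_{n,k}=O_\lambda(\delta^{1/2}/\tau).
\end{equation}

\medskip\noindent\textit{Step 5: the new residual.}
Let $w=w_1+w_2$. Since $D_t\xi_{n,k}=0$ and $\omega\le1/\tau$, the bounds \eqref{osc}, \eqref{amp}, and \eqref{num} give
\begin{equation}\label{e3}
\|D_tw_2+w_2\cdot\nabla v\|_*\lesssim\frac{\delta^{1/2}}{\tau\kappa}\le s\delta_+ .
\end{equation}
By \eqref{w1} and \eqref{amp},
\begin{equation}\label{e4}
\|w-w_0\|_\infty\lesssim sr\delta^{1/2}\log\lambda,\qquad\|w\otimes w-w_0\otimes w_0\|_\infty\lesssim s\delta_+\log\lambda .
\end{equation}
Two waves $(n,k)$ and $(n',l)$ overlap in time only if $|n-n'|\le1$, and then $k+l=0$ forces $n=n'$. Therefore \eqref{geo} gives
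\begin{equation}\label{ww}
w_0\otimes w_0=\rho I+\bar R+\Gamma+\frac12\sum_{k+l\ne0}aa'\,(B_k\otimes B_l+B_l\otimes B_k)\,\ee^{i\kappa\xi},
\end{equation}
where the sum runs over overlapping pairs, $a=a_{n,k}$, $a'=a_{n',l}$, and $\xi=\xi_{n,k}+\xi_{n',l}$. By \eqref{flow}, $\nabla\xi-(k+l)=O_\lambda(sr)$, and so $|\nabla\xi|\ge1/2$. Multiples of $I$ contribute only gradients to the divergence, and \eqref{bel} gives
\[
\dv\big(aa'M_{kl}\ee^{i\kappa\xi}\big)=M_{kl}\big[\nabla(aa')+i\kappa aa'(\nabla\xi-k-l)\big]\ee^{i\kappa\xi}.
\]
The bracket is $O_\lambda(\delta\lambda+\kappa\delta sr)=O_\lambda(\kappa s\delta_+)$. Hence by \eqref{osc},
\begin{equation}\label{e5}
\|\dv(w_0\otimes w_0-\bar R-\Gamma)\|_*\lesssim s\delta_+ .
\end{equation}
Now expand
\[
\cF(v+w)=P\Big[-\dv R+\partial_tw_1+\dv(v\otimes w_1+w_1\otimes v)+D_tw_2+w_2\cdot\nabla v+\dv(w\otimes w)\Big].
\]
By \eqref{e1} and \eqref{e2}, the first three terms equal $-P\dv(\bar R+\Gamma)$ up to an error of size $s\delta_+\log\lambda$. By \eqref{e4} and \eqref{e5}, the last term cancels this with an error of the same size. With \eqref{e3}, we obtain
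\begin{equation}\label{res}
\|\cF(v+w)\|_*\lesssim s\delta_+\log\lambda .
\end{equation}

For the energy, integration by parts gives $|(\tilde v,w_1)|\lesssim\omega\tau\delta=s\delta_+$. By \eqref{osc}, the same bound holds for $(\tilde v,w_2)$ and for the integral of the oscillatory sum in \eqref{ww}. Since $\bar R+\Gamma$ is trace free, \eqref{e4} yields
\begin{equation}\label{en}
\big|\,\|\tilde v+w\|^2-\|\tilde v\|^2-3|\Omega|\rho\,\big|\lesssim s\delta_+\log\lambda .
\end{equation}

\medskip\noindent\textit{Step 6: truncation.}
Define
\[
v_{q+1}=v+(P_{\lambda_+}-P_N)w .
\]
Then $P_Nv_{q+1}=W+V$, and $v_{q+1}-W$ is $C^1$ in time. The difference between $v+w$ and $v_{q+1}$ is $P_Nw_2+(P-P_{\lambda_+})w$. We claim that it and its time derivative are $O(\lambda^{-1})$ in the supremum norm.

Indeed, by \eqref{amp} and \eqref{num}, both $w_2$ and $\partial_tw_2$ are sums of waves with amplitudes $O_\lambda(\kappa)$. So the second bound in \eqref{osc} applies to their Fourier coefficients of order at most $N$. For the high frequencies, $\partial_tS=O_\lambda(\lambda)$ gives $\|w\|_{H^m}+\|\partial_tw\|_{H^m}\lesssim\kappa^{m+2}$. The tails above $\lambda_+$ are therefore at most $C\lambda_+^{2-m}\kappa^{m+2}\lesssim\lambda_+^4s^m$, and we take $m$ large.

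Since $\lambda^{-1}\le s\delta_+$, the estimates \eqref{res} and \eqref{en} remain true with $v_{q+1}$ in place of $v+w$. The field $\cF(v_{q+1})$ takes values in $H_{2\lambda_+}$. Thus \eqref{star} and the definition of $\rho$ give
\[
\|R_{q+1}\|_\infty\lesssim s\delta_+\log^2\lambda,\qquad|G_{q+1}-3C_0\delta_+|\lesssim s\delta_+\log\lambda,\qquad\|v_{q+1}-v-w_0\|_\infty\lesssim s\delta^{1/2}\log\lambda .
\]
As $\lambda_0\to\infty$, we have $s\log^2\lambda\to0$ uniformly in $q$. So for large $\lambda_0$, \eqref{ind} holds with $q+1$ in place of $q$, and the induction closes.
\end{proof}

\section{Conclusions and Future Directions}

For a periodic flow stirred at the largest scale, we have found the regularity at which DA from finitely many modes becomes possible at infinite Reynolds number. Above the H\"older exponent $1/5$, thirteen signals suffice, uniformly in time and viscosity. Below it, no finite set of modes suffices, even if the energy is also observed and the solutions are dissipative. The Kolmogorov-Onsager exponent $1/3$ lies on the favorable side.

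Several problems remain. We do not decide the endpoint $\alpha=1/5$, and we prove sharpness of the line $\zeta_2+\zeta_3=1$ only at the point $(2/5,3/5)$. The solutions of section 4 are built path by path, and we do not claim that they are adapted or that they are limits of exact NSE solutions. Our method does not cover no-slip walls or steady forces. For computation, the main question is how much the noise amplification in Algorithm \ref{alg} can be reduced by observing more modes.

\end{document}
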